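\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,textwidth=160mm,textheight=232mm,centering]{geometry}
\usepackage{amssymb,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[1]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\A}{\mathbf A}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Sib}{\operatorname{Sib}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\eps}{\varepsilon}

\title{Binary trees and the exponents of close divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

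\begin{document}
\begin{abstract}
Let $\alpha_k$ be the critical value of $a$ for the property that almost all integers $n$ have $k$ divisors within a factor $1+(\log n)^{-a}$ of one another. We determine $\alpha_k$ for every $k\geq2$. It equals $(\log3-1)/S_k$, where $S_k$ is the least total weight of a binary tree with $k$ leaves that is grown one node at a time, each new weight being the root of an explicit equation. This solves the entropy optimization problem of Ford, Green and Koukoulopoulos, to which the question had been reduced by Hou and Zhao and by Mao and Song. We deduce Tenenbaum's conjecture that $\alpha_k$ is strictly decreasing, closed formulas for $\alpha_3$, $\alpha_4$ and $\alpha_5$, and the order of magnitude of $\alpha_k$. The main step is an entropy inequality which shows that no flag of subspaces does better than the best flag of partitions.
\end{abstract}
\maketitle

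\section{Introduction}

Fix an integer $k\geq2$. Denote by $\alpha_k$ the supremum of those real $a$ for which the integers $n$ having divisors $d_1<\cdots<d_k$ with
\[
 d_k/d_1\leq1+(\log n)^{-a}
\]
form a set of natural density one. We are concerned with the value of this exponent.

The upper bound of Erd\H{o}s and Hall \cite{EH} and the lower bound of Maier and Tenenbaum \cite{MT84} together give $\alpha_2=\log3-1$. For $k\geq3$, Maier and Tenenbaum \cite{MT09} obtained lower bounds and showed that $\alpha_k\leq(\log2)/(k+1)$. These estimates do not separate consecutive exponents, and the following conjecture has remained open; see also the discussion in \cite[Section~1]{FGK}.

\begin{conjecture}[Tenenbaum \cite{Ten}]\label{conj:Ten}
The sequence $(\alpha_k)_{k\geq2}$ is strictly decreasing.
\end{conjecture}

Ford, Green and Koukoulopoulos \cite{FGK} modelled the problem by a random set $\A\subset\N$ that contains each $i$ independently with probability $1/i$. Their threshold $\beta_k$ is the supremum of the $c<1$ such that some integer is a subset sum of $\A\cap[D^c,D]$ in $k$ different ways, with probability tending to one as $D\to\infty$. They conjectured the identity
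\begin{equation}\label{eq:transfer}
 \alpha_k=\frac{\beta_k}{1-\beta_k}
\end{equation}
and proved one of the two inequalities. The other was proved recently by Hou and Zhao \cite{HZ} and by Mao and Song \cite{MS}. These papers also complete the identification of $\beta_k$ with the value of an optimization problem posed in \cite{FGK}, which ranges over flags of subspaces of $\Q^k$ and measures on $\{0,1\}^k$. They do not evaluate either side of \eqref{eq:transfer}. In \cite{FGK}, one family of flags, the binary flags, is used to show that $\beta_k\geq k^{-1/\eta-o(1)}$ with $\eta=0.3533\ldots$. Formulas for $\beta_3$ and $\beta_4$ are announced there, with the proofs deferred.

We solve the optimization problem for every $k$. To state the answer, call a finite nonempty set $T$ of binary words a \emph{tree} if it is closed under taking prefixes. Its elements are \emph{nodes}, the empty word $o$ is the \emph{root}, and the children of $v$ are $v0$ and $v1$. The children of nodes that are not themselves nodes are the \emph{leaves}. They form a set $\partial T$ of size $|T|+1$. A \emph{weighting} of $T$ is a function $w:T\to(0,\infty)$ such that $w_v\geq\frac83w_p$ whenever the node $v$ is a child of $p$. We write $w(T)=\sum_{v\in T}w_v$.

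For $s\geq0$, let $U_s\leq\Q^{\partial T}$ consist of the vectors that are constant on the leaves below $v$, for each node $v$ with $w_v>s$. With $H$ denoting Shannon entropy, put
\begin{equation}\label{eq:Psi}
 \Psi(T)=\Psi(T,w)=\max_X\int_0^\infty H(X\bmod U_s)\,ds,
\end{equation}
where $X$ runs over the random elements of $\{0,1\}^{\partial T}$. This maximum is an elementary function of the weights, given by the recursion \eqref{eq:recursion} below. For example, $\Psi(\{o\})=w_o\log3$.

A \emph{growth sequence} is an enumeration $u_1=o,u_2,\ldots,u_{k-1}$ of the nodes of a tree in which every node comes after its parent. We shall see that each growth sequence has exactly one weighting with $w_o=1$ and
\begin{equation}\label{eq:balance}
 \Psi(\{u_1,\ldots,u_j\})=\Psi(\{u_1,\ldots,u_{j-1}\})+w_{u_j}
 \qquad(2\leq j\leq k-1).
\end{equation}
We call it the \emph{balanced} weighting. Its values are found one after another from \eqref{eq:balance}. Let $S_k$ be the minimum of $w_{u_1}+\cdots+w_{u_{k-1}}$ over the finitely many growth sequences of length $k-1$, each with its balanced weighting.

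\begin{theorem}\label{thm:main}
For every integer $k\geq2$,
\[
 \alpha_k=\frac{\log3-1}{S_k},\qquad
 \beta_k=\frac{\log3-1}{S_k+\log3-1}.
\]
\end{theorem}

The first consequence is Conjecture~\ref{conj:Ten}, in a stronger form.

\begin{corollary}\label{cor:monotone}
For every $k\geq2$ we have $k\alpha_{k+1}<(k-1)\alpha_k$.
\end{corollary}

For small $k$ the minimum has a closed form. Put $\kappa=\log\bigl(2/(e-1)\bigr)$ and
\begin{align*}
 A_2&=\kappa^{-1}\log(3/2)=2.670655\ldots,\\
 A_3&=\kappa^{-1}\bigl(\log3+A_2-A_2\log(2+2^{1/A_2})\bigr)=3.844486\ldots,\\
 A_4&=\kappa^{-1}\bigl(\log3+A_2(1-\log2)+A_3-A_3\log(2+2^{1/A_3})\bigr)=8.521783\ldots.
\end{align*}

\begin{corollary}\label{cor:values}
For $k=3,4,5$ we have $S_k=1+A_2+\cdots+A_{k-1}$. Thus
\[
 \alpha_3=0.02686503\ldots,\qquad
 \alpha_4=0.01312181\ldots,\qquad
 \alpha_5=0.00614907\ldots.
\]
\end{corollary}

The corresponding values of $\beta_3$ and $\beta_4$ are those announced in \cite{FGK}, where the constants are written as $\xi=1/A_2$ and $\lambda=A_2/A_3$. For large $k$ we obtain the order of magnitude in terms of the exponent $\eta_*=\liminf_{k\to\infty}\log k/\log(1/\beta_k)$ of Ford, Koukoulopoulos and Tao \cite{FKT}.

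\begin{corollary}\label{cor:order}
For every $k\geq2$,
\[
 \frac{\log3-1}{k^{1/\eta_*}}\leq\alpha_k\leq\frac1{k^{1/\eta_*}-1}.
\]
\end{corollary}

Section~\ref{sec:trees} computes $\Psi$ and shows that it is submodular as a function of the tree. The computation adapts the recursion over cells, and the accompanying $\rho$-equations, that are used in \cite{FGK} to find optimal measures. Section~\ref{sec:lower} turns a balanced tree into a feasible flag of partitions. The upper bound, in Section~\ref{sec:upper}, has to deal with all flags. An arbitrary flag still splits the $k$ coordinates along a binary tree, but it may impose linear relations between different branches. We show that the lowest such relation costs more entropy than can be recovered at all the nodes above it. The corollaries are proved in Section~\ref{sec:corollaries}.

Logarithms are natural, and $h=\log3-1$ throughout. We write $\KL(\mu\,\|\,\pi)$ for relative entropy and use the basic facts in \cite[Chapter~2]{CT} without comment. A \emph{cube vector} is a vector with entries in $\{0,1\}$, and $\one$ is the all-ones vector.

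\section{The entropy of a weighted tree}\label{sec:trees}

Let $(T,w)$ be a weighted tree with $n$ nodes. A \emph{vertex} is a node or a leaf. We write $v\leq y$, and say that $v$ lies below $y$, when $y$ is a prefix of $v$. Thus the root is the largest vertex. For a node $v$ and $x\in\Q^{\partial T}$, let $D_v(x)$ be the value of $x$ at the leftmost leaf below $v0$ minus its value at the leftmost leaf below $v1$. These \emph{differences} are coordinates on $\Q^{\partial T}/\Q\one$.

For a vertex $y$, let $Y_y(x)$ be the tuple of the $D_v(x)$ over the nodes $v\leq y$. It vanishes exactly when $x$ is constant on the leaves below $y$, in which case we say that $x$ is \emph{constant on $y$}. If $x$ is a cube vector and $Y_y(x)\ne0$, then $Y_y(x)$ determines $x$ on those leaves. Consequently, for a cube vector $x$ with $Y_{v0}(x)$ and $Y_{v1}(x)$ given, $D_v(x)$ has one, two or three possible values according as $x$ is constant on neither, one or both of the children of $v$. In the last case the values are $0$ and $\pm1$.

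List the nodes as $v_1,\ldots,v_n$ in nondecreasing order of weight, so that ancestors precede descendants. We reveal the differences in the reverse order. Accordingly, the \emph{past} of $v_j$ consists of the $D_{v_i}$ with $i>j$. When we work below a node $y$, only the nodes $v_i\leq y$ are included.

Put $\lambda_o=0$, and $\lambda_y=w_p\log2$ for a vertex $y$ with parent $p$. For a node $y$ and a random cube vector $X$, define
\begin{equation}\label{eq:functional}
\begin{split}
 \mathcal E_y(X)
 &=\int_0^\infty H\bigl((D_v(X))_{v\leq y,\ w_v>s}\bigr)\,ds+\lambda_y\Prob(Y_y=0)\\
 &=\sum_{v\leq y}w_vH\bigl(D_v(X)\mid\text{past of }v\bigr)+\lambda_y\Prob(Y_y=0).
\end{split}
\end{equation}
Here $v$ runs over nodes, and the second equality is the chain rule. Let $R(y)=\max_X\mathcal E_y(X)$, and let $R(y)=\lambda_y$ if $y$ is a leaf. Then $\Psi(T)=R(o)$.

To compute these maxima, put
\[
 \varphi_t(\delta)=t\log(1+2e^{-\delta/t}),\qquad
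 \sigma(t)=\frac1{1+2e^{-t}},
\]
so that $\varphi_t'(\delta)=\sigma(\delta/t)-1$ and $\varphi_t(\kappa t)=t$. For $v\leq y$, let $\Sib(v,y)$ be the set of siblings of the vertices $z$ with $v\leq z<y$. Start from $R_0(y)=\lambda_y$ for every vertex $y$. At step $j$, with $v=v_j$, set $R_j(y)=R_{j-1}(y)$ unless $v\leq y$, and for $v\leq y$ set
\begin{equation}\label{eq:recursion}
 \delta(v,y)=R_{j-1}(y)-\sum_{z\in\Sib(v,y)}R_{j-1}(z),\qquad
 R_j(y)=R_{j-1}(y)+\varphi_{w_v}\bigl(\delta(v,y)\bigr).
\end{equation}

\begin{lemma}\label{lem:Gibbs}
For every node $y$ we have $R(y)=R_n(y)$. The maximum is attained when $Y_y$ has the following law $\pi_y$. Condition on the past of a node $v\leq y$. If $D_v$ has two possible values, they are equally likely. If it has three, then $0,1,-1$ have probabilities $\sigma,(1-\sigma)/2,(1-\sigma)/2$, where $\sigma=\sigma(\delta(v,z)/w_v)$ and $z$ is the largest node with $v\leq z\leq y$ below which all past differences vanish. Moreover, if $Y_y(X)$ has law $\mu$, then
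\begin{equation}\label{eq:stability}
 \mathcal E_y(X)\leq R(y)-w_y\KL(\mu\,\|\,\pi_y).
\end{equation}
\end{lemma}

\begin{proof}
Given a cube vector $x$, call a vertex $z\leq y$ \emph{$j$-quiet} if $D_{v_i}(x)=0$ whenever $i>j$ and $v_i\leq z$. Let $F_j(x)$ be the sum of $R_j(z)$ over those maximal $j$-quiet vertices $z\leq y$ which equal $y$ or have their parent among $v_1,\ldots,v_j$. This depends only on the past of $v_j$. We have $F_n=R_n(y)$, while $F_0$ is $\lambda_y$ if $Y_y(x)=0$ and is zero otherwise. Also $F_j=F_{j-1}$ unless $v_j\leq y$. For $v=v_j\leq y$ we claim that
\begin{equation}\label{eq:Bellman}
 e^{F_j/w_v}=\sum_{D_v}e^{F_{j-1}/w_v},
\end{equation}
the sum being over the possible values of $D_v$ given the past.

If $x$ is constant on neither child of $v$, there is one value and $F_{j-1}=F_j$. If $x$ is constant on exactly one child, there are two values. That child contributes $w_v\log2$ to $F_j$ and nothing to $F_{j-1}$, and the other terms agree. If $x$ is constant on both children, let $z\geq v$ be the maximal $j$-quiet vertex. Its contribution $R_j(z)$ becomes $R_{j-1}(z)$ when $D_v=0$, and becomes the sum of $R_{j-1}$ over $\Sib(v,z)$ when $D_v=\pm1$. In this case \eqref{eq:Bellman} is a restatement of \eqref{eq:recursion}.

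The same three cases show that $\pi_y(D_v\mid\text{past})=e^{(F_{j-1}-F_j)/w_v}$. Hence
\[
 -\sum_{v\leq y}w_v\log\pi_y(D_v\mid\text{past})=F_n-F_0.
\]
Take expectations under $\mu$ and compare with \eqref{eq:functional}. This gives
\[
 R_n(y)-\mathcal E_y(X)
 =\sum_{v\leq y}w_v\,\E\KL\bigl(\mu(D_v\mid\text{past})\,\|\,\pi_y(D_v\mid\text{past})\bigr).
\]
The right side vanishes for $\mu=\pi_y$. In general it is at least $w_y\KL(\mu\,\|\,\pi_y)$, by the chain rule and $w_v\geq w_y$.
\end{proof}

The two branches below a node interact only weakly. For $y=v_i$ and $j\geq i$, we measure the interaction by
\[
 \Gamma_j(y)=R_j(y0)+R_j(y1)-R_j(y),\qquad\Gamma(y)=\Gamma_n(y).
\]
Telescoping gives
\begin{equation}\label{eq:telescope}
 \delta(v_j,y)=\lambda_{v_j}-\sum_{v_j<z\leq y}\Gamma_{j-1}(z),\qquad
 \Psi(T)=\sum_{l\in\partial T}\lambda_l-\sum_{y\in T}\Gamma(y).
\end{equation}
The initial value $\Gamma_i(y)$ is $g_y=w_y\log\bigl(4/(2+e^{\lambda_y/w_y})\bigr)$. Since $0\leq\lambda_y\leq\frac38w_y\log2$ and $\log(4/(2+2^{3/8}))=0.1933\ldots$, we have
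\begin{equation}\label{eq:g}
 \tfrac23w_y\log\tfrac43\leq g_y\leq w_y\log\tfrac43.
\end{equation}
After that, $\Gamma_j(y)$ changes only at steps with $v=v_j<y$. If $a$ is the child of $y$ with $v\leq a$, then $\delta(v,y)=\delta(v,a)-\Gamma_{j-1}(y)$, and \eqref{eq:recursion} gives
\begin{equation}\label{eq:update}
 \Gamma_j(y)=\Gamma_{j-1}(y)\int_0^1\sigma\Bigl(\frac{(1-t)\delta(v,a)+t\delta(v,y)}{w_v}\Bigr)\,dt.
\end{equation}
In particular, $\Gamma_j(y)$ is positive and nonincreasing in $j$. Put $q_y=\pi_y(Y_y=0)$ for a node $y$, and $q_y=1$ for a leaf. For a node $y$, put $\rho_y=q_{y0}q_{y1}$.

\begin{lemma}\label{lem:bounds}
Let $p=v_i$ be a node. Then
\begin{equation}\label{eq:path}
 \sum_{z\geq p}\Gamma_j(z)\leq w_p\log\tfrac43\qquad(j\geq i),
\end{equation}
and $\delta(v,y)\geq w_p\log\frac32$ whenever the node $v$ is a child of $p$ and $y\geq v$. For all nodes $v\leq y$,
\begin{equation}\label{eq:sigma}
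 \tfrac13\leq\sigma\bigl(\delta(v,y)/w_v\bigr)\leq\tfrac25,
 \qquad q_y\leq\tfrac25\rho_y,\qquad\Gamma(y)\leq g_y\rho_y.
\end{equation}
\end{lemma}

\begin{proof}
We argue downwards from the root, where $\delta(o,o)=0$. Suppose that $\delta(p,o)\geq0$. By telescoping and \eqref{eq:recursion},
\[
 \sum_{z\geq p}\Gamma_i(z)=2w_p\log2-w_p\log\bigl(2+e^{\delta(p,o)/w_p}\bigr)\leq w_p\log\tfrac43.
\]
This proves \eqref{eq:path}, as the sum is nonincreasing in $j$. For a child $v$ of $p$, \eqref{eq:telescope} then gives $\delta(v,y)\geq w_p\log2-w_p\log\frac43=w_p\log\frac32$, and the induction continues.

We now know that $0\leq\delta(v,y)\leq\lambda_v\leq\frac38w_v\log2$. Since $\sigma$ is increasing and $\sigma(\frac38\log2)=0.393\ldots$, the first assertion of \eqref{eq:sigma} follows. Lemma~\ref{lem:Gibbs} gives $q_y=\prod_{v\leq y}\sigma(\delta(v,y)/w_v)$, and $\delta(v,y)\leq\delta(v,a)$ when $v$ lies below the child $a$ of $y$. Thus $q_y\leq\frac25\rho_y$. Finally, the integral in \eqref{eq:update} is at most $\sigma(\delta(v,a)/w_v)$, and the product of these bounds over $v<y$ is $\rho_y$.
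\end{proof}

Call a node \emph{terminal} if both its children are leaves. Under $\pi_o$,
\begin{equation}\label{eq:signs}
 H(D_v\mid\text{past of }v)>1\ \text{ if $v$ is terminal},\qquad
 H(D_v\mid\text{past of }v)<1\ \text{ otherwise}.
\end{equation}
Indeed, at a terminal node the conditional law is $(\sigma,\frac{1-\sigma}2,\frac{1-\sigma}2)$ with $\frac13\leq\sigma\leq\frac12$, whose entropy is at least $\frac32\log2>1$. If a child of $v$ is a node, then $X$ is constant on that child with probability at most $\frac25$. The conditional entropy is then at most $\frac25\log3+\frac35\log2<1$.

The next estimate, of Littlewood--Offord type, is what will make linear relations expensive.

\begin{lemma}\label{lem:LO}
Let $y$ be a node, and let $\ell$ be a nonzero linear combination of the $D_v$ with $v\leq y$. Then $\pi_y(\ell=0)\leq\frac7{10}$.
\end{lemma}

\begin{proof}
Write $\ell(x)=\sum_lc_lx_l$ over the leaves below $y$, and let $c(z)$ be the sum of the $c_l$ with $l\leq z$. The $c_l$ are not all zero, and $c(y)=0$. Let $X$ be a random cube vector with $Y_y(X)$ distributed as $\pi_y$, and reveal its differences in order.

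At any moment, consider the maximal vertices below which all differences have been revealed. They partition the leaves, and revealing $D_v$ replaces $v0$ and $v1$ by $v$. Call one of these vertices $z$ \emph{active} if $X$ is constant on $z$ and $c(z)\neq0$. Up to a quantity determined by the revealed differences, $\ell(X)$ is the sum, over the active $z$, of $c(z)$ times the value of $X$ on $z$. There are active vertices at the start and none at the end. So there is a first node $v$ such that, just before $D_v$ is revealed, active vertices exist and are all children of $v$. This is a stopping time, and we condition on the past of $v$.

If $X$ is constant on just one child, then this child is active and its value is uniform on $\{0,1\}$. So $\ell(X)=0$ with probability at most $\frac12$. If $X$ is constant on both children, then $\ell(X)=0$ is a nontrivial affine equation in their two values, and it has at most two solutions in $\{0,1\}^2$. It therefore fails at $(1,0)$, or at $(0,1)$, or at both $(0,0)$ and $(1,1)$. By \eqref{eq:sigma}, each of these three events has probability at least $\frac3{10}$.
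\end{proof}

We next vary the tree, keeping the weights fixed.

\begin{lemma}\label{lem:submodular}
Let $T'\subseteq T''\subset T$ be trees, and let $u\in T$ be a leaf of both $T'$ and $T''$. Then
\[
 \varphi_{w_u}(\lambda_u)\leq\Psi(T''\cup\{u\})-\Psi(T'')\leq\Psi(T'\cup\{u\})-\Psi(T').
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ and $\Gamma^u$ denote the interactions in $T'$ and $T'\cup\{u\}$. They agree at the nodes of $T'$ that are not above $u$. We first show that
\begin{equation}\label{eq:halving}
 \Gamma^u(y)\leq\tfrac12\Gamma(y)\qquad(y>u).
\end{equation}
Run the two recursions along the same list of nodes, with $u=v_m$, letting the recursion for $T'$ skip step $m$. They agree before that step. At step $m$, the interaction $\Gamma^u_j(y)$ acquires an extra factor of at most $\frac25$.

Let $p$ be the parent of $u$, and consider a later step $j$ with $v=v_j<y$. By \eqref{eq:telescope} and the positivity of interactions, each $\delta(v,\cdot)$ for the larger tree exceeds its value for $T'$ by at most
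\[
 E_j=\sum_{z>u,\ z>v}\Gamma_{j-1}(z).
\]
On $[0,\infty)$ we have $0<(\log\sigma)'\leq\frac23$, and $w_v\geq w_u\geq\frac83w_p$. Hence the integral in \eqref{eq:update} grows by a factor of at most $\exp(E_j/(4w_p))$. Every time a node $z$ occurs in some $E_j$, its interaction is multiplied at that step by at most $\frac25$. Therefore \eqref{eq:path} gives
\[
 \sum_{j>m}E_j\leq\frac1{1-2/5}\sum_{z\geq p}\Gamma_m(z)\leq\tfrac53w_p\log\tfrac43.
\]
It follows that $\Gamma^u(y)/\Gamma(y)\leq\frac25(\frac43)^{5/12}<\frac12$, which is \eqref{eq:halving}.

By \eqref{eq:telescope},
\[
 \Psi(T'\cup\{u\})-\Psi(T')=\varphi_{w_u}(\lambda_u)+\sum_{y>u}\bigl(\Gamma(y)-\Gamma^u(y)\bigr).
\]
This identity, applied to $T''$, proves the first inequality of the lemma. For the second we may assume that $T''=T'\cup\{u'\}$. With the evident notation, the difference between the two increments is
\[
 \sum_{y>u,\ y>u'}\bigl(\Gamma(y)-\Gamma^u(y)-\Gamma^{u'}(y)+\Gamma^{u,u'}(y)\bigr).
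\]
Every term is nonnegative by \eqref{eq:halving}.
\end{proof}

A \emph{subtree with top $p$} is a set of nodes below $p$ that contains $p$ and contains the parent of each of its other members. We regard it as a weighted tree with root $p$.

\begin{definition}
A weighted tree is \emph{admissible} if $\Psi(T')\geq w(T')+hw_p$ for every node $p$ and every subtree $T'$ with top $p$.
\end{definition}

Admissibility passes to subtrees and is unaffected by rescaling the weights.

\begin{lemma}\label{lem:balanced}
Every growth sequence has a unique balanced weighting. This weighting is admissible, and it satisfies $w_u\geq A_2w_p$ whenever the node $u$ is a child of $p$.
\end{lemma}

\begin{proof}
Suppose that a tree $T'$ has been weighted, and that $u$ is a leaf of $T'$ with parent $p$. For $w_u\geq\frac83w_p$, consider
\[
 f(w_u)=\Psi(T'\cup\{u\})-\Psi(T')-w_u.
\]
This function is continuous by \eqref{eq:functional}. It is also strictly increasing. To see this, increase $w_u$ by $\eps$ while keeping the maximizing law fixed. The integral in \eqref{eq:functional} increases by at least $\eps H(D_u\mid\text{past of }u)$, which exceeds $\eps$ by \eqref{eq:signs}.

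Lemma~\ref{lem:submodular} gives $f(w_u)\geq\varphi_{w_u}(\lambda_u)-w_u$, so $f(\lambda_u/\kappa)\geq0$. The same lemma bounds the increment above by the increment for the tree consisting of the ancestors of $u$. There $u$ comes last in the recursion, so Lemma~\ref{lem:bounds} gives $f(w_u)\leq\varphi_{w_u}(w_p\log\frac32)-w_u$. Thus $f(A_2w_p)\leq0$. As $A_2>\frac83$, the function $f$ has exactly one zero, and this zero is at least $A_2w_p$.

To prove admissibility, let $T'$ be a subtree with top $p$, and let $P$ be the set of nodes $z>p$. Add the nodes of $T'\setminus\{p\}$ to $P\cup\{p\}$ in the order of the growth sequence. When $u_j$ is added, the current tree is contained in $\{u_1,\ldots,u_{j-1}\}$. Lemma~\ref{lem:submodular} and \eqref{eq:balance} therefore give
\begin{equation}\label{eq:embedded}
 \Psi(P\cup T')-\Psi(P\cup\{p\})\geq w(T')-w_p.
\end{equation}
Since $\Psi(\{p\})=(h+1)w_p$, it remains to show that the left side does not decrease when $P$ is deleted.

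Run the recursion for $P\cup T'$. The nodes of $P\cup\{p\}$ come first, say $p=v_i$. Let $m=|P\cup T'|$ and $\Sigma_j=\sum_{z\geq p}\Gamma_j(z)$. The left side of \eqref{eq:embedded} equals
\[
 R(p0)+R(p1)-2w_p\log2+\Sigma_i-\Sigma_m,
\]
and the first three terms do not depend on $P$. For $j>i$, let $a$ be the child of $p$ with $v_j\leq a$. Summing \eqref{eq:update} over the nodes $z\geq p$ gives
\[
 \Sigma_j=\int_0^{\Sigma_{j-1}}\sigma\Bigl(\frac{\delta(v_j,a)-t}{w_{v_j}}\Bigr)\,dt,
\]
where $\delta(v_j,a)$ does not depend on $P$ either. Hence $\Sigma_m$ is obtained from $\Sigma_i$ by a $1$-Lipschitz map independent of $P$, and $\Sigma_i-\Sigma_m$ is a nondecreasing function of $\Sigma_i$. By \eqref{eq:path}, $\Sigma_i\leq w_p\log\frac43$, and equality holds when $P$ is deleted.
\end{proof}

\section{From trees to flags}\label{sec:lower}

We recall the optimization problem of \cite{FGK} in the form used in \cite{HZ}. A \emph{complete system} consists of the following data:
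\begin{itemize}
\item subspaces $\Q\one=V_0<V_1<\cdots<V_r\leq\Q^k$, spanned by cube vectors, such that $\dim V_j=j+1$ and no two coordinates agree identically on $V_r$;
\item real numbers $1\geq c_1\geq\cdots\geq c_{r+1}\geq0$, of which $b=c_{r+1}$ is the \emph{endpoint};
\item for $1\leq j\leq r$, a random cube vector $X_j$ with values in $V_j$.
\end{itemize}
A \emph{subflag} is a chain of subspaces $\Q\one=W_0\leq W_1\leq\cdots\leq W_r$ with $W_j\leq V_j$. The system is \emph{feasible} if every subflag satisfies
\begin{equation}\label{eq:feasible}
 \sum_{j=1}^r(c_j-c_{j+1})\bigl(H(X_j\bmod W_j)-\dim(V_j/W_j)\bigr)\geq b\dim(V_r/W_r).
\end{equation}
This is the weak entropy condition after summation by parts. The following theorem is our only arithmetic input. It combines \cite[Theorems~6 and~7]{FGK} with \cite[Theorems~2 and~4]{HZ}. See also \cite[Theorems~1.2 and~1.5]{MS}, where some local corrections to the arguments of \cite{FGK} are supplied.

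\begin{theorem}[\cite{FGK,HZ,MS}]\label{thm:input}
For every $k\geq2$, the number $\beta_k$ is the supremum of the endpoints of the feasible complete systems in $\Q^k$. It lies in $(0,1)$, and \eqref{eq:transfer} holds.
\end{theorem}

If $T'\subseteq T$ are trees, we identify $\Q^{\partial T'}$ with the space of vectors in $\Q^{\partial T}$ that are constant on each leaf of $T'$. On this space the differences $D_v$ with $v\in T'$ keep their meaning, and the others vanish.

\begin{lemma}\label{lem:lower}
If $(T,w)$ is admissible, has $k$ leaves and satisfies $w_o=1$, then $\alpha_k\geq h/w(T)$.
\end{lemma}

\begin{proof}
Put $n=k-1$. Fix an ordering of $T$ by weight, and use the induced ordering on each tree $T'\subseteq T$. Let $X(T')$ be a random cube vector attaining $\Psi(T')$ as in Lemma~\ref{lem:Gibbs}. For $v\in T'$, put
\[
 \eps_v(T')=H\bigl(D_v(X(T'))\mid\text{past of }v\bigr)-1.
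\]
By \eqref{eq:signs}, this is positive if $v$ is terminal in $T'$ and negative otherwise. Admissibility gives
\begin{equation}\label{eq:excess}
 \sum_{v\in T'}w_v\eps_v(T')=\Psi(T')-w(T')\geq h.
\end{equation}

We dismantle $T$ one node at a time. Start with $T_n=T$ and with counters $B_v=1$ for $v\in T$. For $j=n,\ldots,1$ in turn, let $\tau_j$ be the minimum of $B_v/\eps_v(T_j)$ over the terminal nodes $v$ of $T_j$, and let $u_j$ attain it. Subtract $\tau_j\eps_v(T_j)$ from $B_v$ for each $v\in T_j$, and put $T_{j-1}=T_j\setminus\{u_j\}$. All counters stay nonnegative, and that of $u_j$ is zero when $u_j$ is removed. For $i\leq m\leq n$, the value of $B_{u_i}$ just before step $m$ is therefore
\begin{equation}\label{eq:partial}
 \sum_{j=i}^m\tau_j\eps_{u_i}(T_j).
\end{equation}
In particular, this sum is nonnegative, and it equals $1$ when $m=n$. Take $m=n$, multiply by $w_{u_i}$ and sum over $i$. By \eqref{eq:excess} we obtain $w(T)\geq h\sum_j\tau_j$.

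Define $V_j=\Q^{\partial T_j}$ and $X_j=X(T_j)$ for $1\leq j\leq n$. Put $b=(1+\sum_j\tau_j)^{-1}$, $c_{n+1}=b$ and $c_j=c_{j+1}+b\tau_j$, so that $c_1=1$. This is a complete system with $b/(1-b)\geq h/w(T)$. By Theorem~\ref{thm:input}, it is enough to verify \eqref{eq:feasible}.

Given a subflag, let $P_j$ be the set of nodes $v$ for which some $x\in W_j$ has $D_v(x)\ne0$ while all differences in the past of $v$ vanish at $x$. These are the pivots of $W_j/\Q\one$ under row reduction. Hence $P_j\subseteq T_j$ and $\dim(V_j/W_j)=|T_j\setminus P_j|$, and the sets $P_j$ increase with $j$. If $v\notin P_j$, then $D_v(X_j)$ is determined by $X_j\bmod W_j$ together with the past of $v$. The chain rule for mutual information gives
\[
 H(X_j\bmod W_j)
 \geq\sum_{v\in T_j}I\bigl(X_j\bmod W_j\,;D_v(X_j)\mid\text{past of }v\bigr)
 \geq\sum_{v\in T_j\setminus P_j}\bigl(1+\eps_v(T_j)\bigr).
\]
So the left side of \eqref{eq:feasible} is at least
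\[
 b\sum_{i=1}^n\ \sum_{j:\ u_i\in T_j\setminus P_j}\tau_j\eps_{u_i}(T_j).
\]
Each inner sum is empty or of the form \eqref{eq:partial}, and $m=n$ when $u_i\notin P_n$. The total is therefore at least $b\,|T\setminus P_n|=b\dim(V_n/W_n)$.
\end{proof}

\section{From flags to trees}\label{sec:upper}

In a general flag, the differences belonging to two branches of the tree may be linearly dependent. We compensate by including, for each node, the entropy of the linear information that its two branches share. The following inequality says that the total still cannot exceed $\Psi$.

\begin{lemma}\label{lem:key}
Let $(T,w)$ be a weighted tree, let $V\leq\Q^{\partial T}$, and let $X$ be a random cube vector with values in $V$. For $s\geq0$ and a vertex $y$, put
\[
 K_s(y)=\{x\in V:D_v(x)=0\text{ for all nodes }v\leq y\text{ with }w_v>s\}.
\]
For a node $y$, put $L_s(y)=K_s(y0)+K_s(y1)$. Then
\[
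 \int_0^\infty\Bigl(H(X\bmod K_s(o))+\sum_{y\in T}H(X\bmod L_s(y))\Bigr)\,ds\leq\Psi(T).
\]
\end{lemma}

\begin{proof}
Abbreviate $H(X\bmod W)$ to $H[W]$. For a vertex $y$, define
\[
 G(y)=\int_0^\infty\Bigl(H[K_s(y)]+\sum_{z\in T,\ z\leq y}H[L_s(z)]\Bigr)\,ds+\lambda_y\Prob(Y_y=0).
\]
We must show that $G(o)\leq R(o)$.

Let $y$ be a node with children $a,a'$, and put
\[
 J_s(y)=H[K_s(a)]+H[K_s(a')]-H[K_s(a)\cap K_s(a')]-H[L_s(y)].
\]
The variable $X\bmod L_s(y)$ is a function of $X\bmod K_s(a)$ and also of $X\bmod K_s(a')$. Hence $J_s(y)$ is the mutual information of the last two variables conditional on the first, and $J_s(y)\geq0$. Next, $H[K_s(y)]-H[K_s(a)\cap K_s(a')]$ equals $H(D_y\mid Y_a,Y_{a'})$ if $s<w_y$, and is zero otherwise.

Write $\theta=\Prob(Y_a=Y_{a'}=0)$. Separating the cases in which $D_y$ has one, two or three possible values, we find that
\begin{align*}
 w_yH(D_y\mid Y_a,Y_{a'})+\lambda_y\Prob(Y_y=0)
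 &\leq w_y(\log2)\bigl(\Prob(Y_a=0)+\Prob(Y_{a'}=0)-2\theta\bigr)\\
 &\qquad+\theta w_y\log\bigl(2+e^{\lambda_y/w_y}\bigr)\\
 &=\lambda_a\Prob(Y_a=0)+\lambda_{a'}\Prob(Y_{a'}=0)-g_y\theta.
\end{align*}
Consequently
\begin{equation}\label{eq:one-node}
 G(y)\leq G(a)+G(a')-g_y\theta-\int_0^\infty J_s(y)\,ds\leq G(a)+G(a').
\end{equation}

Call a vertex $y$ \emph{regular} if $L_0(z)=V$ for every node $z\leq y$. Leaves are regular and satisfy $G=R$. For a regular node $y$, all the terms $H[L_s(z)]$ vanish, since $L_s(z)\supseteq L_0(z)$. Thus $G(y)=\mathcal E_y(X)\leq R(y)$. We may therefore assume that the root is irregular.

Let $y$ be a minimal irregular node. We claim that
\begin{equation}\label{eq:penalty}
 G(y)\leq R(a)+R(a')-\tfrac43g_y\rho_y.
\end{equation}
The children $a,a'$ are regular and $L_0(y)\ne V$. Neither child is a leaf, because $K_0(l)=V$ for a leaf $l$. Let $Z=X\bmod L_0(y)$. The quotient map $V\to V/L_0(y)$ is nonzero and vanishes on both $K_0(a)$ and $K_0(a')$. Hence there are nonzero linear maps $\psi,\psi'$, defined on the full coordinate spaces of $Y_a$ and $Y_{a'}$, such that $Z=\psi(Y_a)=\psi'(Y_{a'})$.

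Put $\bar w=\min(w_a,w_{a'})$ and $\gamma=g_y/\bar w$. For $s<\bar w$ we have $J_s(y)=I(Y_a;Y_{a'}\mid Z)$. Write $\mu_a$ and $\mu_{a'}$ for the laws of $Y_a$ and $Y_{a'}$. Then \eqref{eq:one-node} and \eqref{eq:stability} give $G(y)\leq R(a)+R(a')-\bar w\,\Xi$, where
\[
 \Xi=\KL(\mu_a\,\|\,\pi_a)+\KL(\mu_{a'}\,\|\,\pi_{a'})+I(Y_a;Y_{a'}\mid Z)+\gamma\theta.
\]
Let $\nu(d,d')=\pi_a(d)\pi_{a'}(d')$, except that $\nu(0,0)=e^{-\gamma}\rho_y$. Using $\mu$ for the probability mass functions of the variables shown, we have
\[
 \Xi=\E\log\frac{\mu(Y_a,Y_{a'})\,\mu(Z)}{\nu(Y_a,Y_{a'})}.
\]
Let $M(\zeta)$ be the sum of $\nu(d,d')$ over the pairs with $\psi(d)=\psi'(d')=\zeta$. Apply the log-sum inequality first on each event $Z=\zeta$, and then to the law of $Z$. This gives
\begin{equation}\label{eq:Xi}
 \Xi\geq\sum_\zeta\mu(\zeta)\log\frac{\mu(\zeta)^2}{M(\zeta)}
 \geq-2\log\sum_\zeta\sqrt{M(\zeta)}.
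\end{equation}

Put $p(\zeta)=\pi_a(\psi=\zeta)$ and $p'(\zeta)=\pi_{a'}(\psi'=\zeta)$. Then $M(\zeta)=p(\zeta)p'(\zeta)$ for $\zeta\neq0$, and $M(0)=p(0)p'(0)-(1-e^{-\gamma})\rho_y$. By Lemma~\ref{lem:LO}, both $p(0)$ and $p'(0)$ are at most $\frac7{10}$. The concavity of the square root and the Cauchy--Schwarz inequality give
\[
 \sum_\zeta\sqrt{M(\zeta)}
 \leq\sum_\zeta\sqrt{p(\zeta)p'(\zeta)}-\frac{(1-e^{-\gamma})\rho_y}{2\sqrt{p(0)p'(0)}}
 \leq1-\tfrac57(1-e^{-\gamma})\rho_y.
\]
So \eqref{eq:Xi} yields $\Xi\geq\frac{10}7(1-e^{-\gamma})\rho_y$. By \eqref{eq:g}, $\gamma\leq\frac38\log\frac43<0.11$. Therefore
\[
 \bar w\,\Xi\geq\tfrac{10}7\bigl(1-\tfrac\gamma2\bigr)g_y\rho_y\geq\tfrac43g_y\rho_y,
\]
which proves \eqref{eq:penalty}.

We compare this loss with the interactions on the path $y=y_0<y_1<\cdots$ to the root. By \eqref{eq:sigma}, $\rho_{y_i}\leq q_{y_{i-1}}\leq\frac25\rho_{y_{i-1}}$. By \eqref{eq:g}, $g_{y_i}\leq\frac32(\frac38)^ig_y$. The last inequality of \eqref{eq:sigma} now gives
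\begin{equation}\label{eq:ancestors}
 \sum_{z\geq y}\Gamma(z)
 \leq g_y\rho_y\Bigl(1+\frac32\sum_{i\geq1}\Bigl(\frac3{20}\Bigr)^i\Bigr)
 =\frac{43}{34}g_y\rho_y<\frac43g_y\rho_y.
\end{equation}

The irregular nodes form a tree $T^*$ whose leaves are regular. Use \eqref{eq:penalty} at the minimal nodes of $T^*$, \eqref{eq:one-node} at its other nodes, and $G\leq R$ at its remaining leaves. Every node of $T^*$ is a minimal one or lies above a minimal one, so \eqref{eq:ancestors} gives
\[
 G(o)\leq\sum_{l\in\partial T^*}R(l)-\frac43\sum_{y\text{ minimal}}g_y\rho_y
 \leq\sum_{l\in\partial T^*}R(l)-\sum_{z\in T^*}\Gamma(z)=R(o).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemmas~\ref{lem:balanced} and~\ref{lem:lower} give $\alpha_k\geq h/S_k$. By Theorem~\ref{thm:input}, it remains to show that the endpoint $b$ of any feasible complete system satisfies $bS_k\leq(1-b)h$.

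Write $V_j=V_{j-1}+\Q\omega_j$ with $\omega_j$ a cube vector. Partition the $k$ coordinates by putting two of them in the same block when they agree identically on $V_j$. For $j=0$ there is one block, and for $j=r$ the blocks are singletons. In passing from $j-1$ to $j$, each block is either left alone or split in two by the values of $\omega_j$. The blocks that are split thus form the nodes of a tree $T$ whose leaves are the $k$ coordinates. Let $T_j$ be the set of nodes split in the first $j$ steps. Then
\[
 \{o\}=T_1\subseteq T_2\subseteq\cdots\subseteq T_r=T,\qquad V_j\leq\Q^{\partial T_j}.
\]
Choose a growth sequence for $T$ having every $T_j$ as an initial segment, and let $w$ be its balanced weighting. We have
\begin{equation}\label{eq:certificate}
 \Psi(T_j)=w(T_j)+h\quad(1\leq j\leq r),\qquad w(T)\geq S_k.
\end{equation}

Let $K_s^j(y)$ and $L_s^j(y)$ be the spaces of Lemma~\ref{lem:key} for the tree $T$ and $V=V_j$. They contain $\one$, lie in $V_j$, and increase with $j$. For each $s$, therefore, $(K_s^j(o))_j$ and the sequences $(L_s^j(y))_j$ with $y\in T$ are subflags.

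We count their codimensions in $V_j$, omitting the index $j$. For a node $y$ with children $a,a'$,
\[
 \codim\bigl(K_s(a)\cap K_s(a')\bigr)+\codim L_s(y)=\codim K_s(a)+\codim K_s(a').
\]
If $w_y\leq s$ or $y\notin T_j$, then $K_s(y)=K_s(a)\cap K_s(a')$. Otherwise $K_s(y)$ has codimension exactly one in this intersection. Indeed, if $y$ is split at step $i\leq j$, then $\omega_i\in V_j$ is constant on $a$ and on $a'$ but not on $y$. Summing over $y\in T$, we obtain
\[
 \codim K_s(o)+\sum_{y\in T}\codim L_s(y)=|\{y\in T_j:w_y>s\}|.
\]
The integral of the right side over $s>0$ is $w(T_j)$.

Add the inequalities \eqref{eq:feasible} for these $k$ subflags, and integrate over $s>0$. The result is
\[
 \sum_{j=1}^r(c_j-c_{j+1})\bigl(G_j-w(T_j)\bigr)\geq b\,w(T),
\]
where
\[
 G_j=\int_0^\infty\Bigl(H(X_j\bmod K_s^j(o))+\sum_{y\in T}H(X_j\bmod L_s^j(y))\Bigr)\,ds.
\]
For $y\notin T_j$ we have $L_s^j(y)=V_j$. The other spaces are exactly those of Lemma~\ref{lem:key} for the tree $T_j$ and the subspace $V_j\leq\Q^{\partial T_j}$. Hence $G_j\leq\Psi(T_j)$. By \eqref{eq:certificate},
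\[
 bS_k\leq b\,w(T)\leq(c_1-b)h\leq(1-b)h.
\]
This proves the formula for $\alpha_k$, and the formula for $\beta_k$ follows from \eqref{eq:transfer}.
\end{proof}

\section{Monotonicity, small values and growth}\label{sec:corollaries}

Theorem~\ref{thm:main} and Lemma~\ref{lem:lower} show that every admissible tree with $k$ leaves satisfies
\begin{equation}\label{eq:minimal}
 w(T)\geq S_kw_o.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:monotone}]
Take a balanced tree with $k$ nodes and total weight $S_{k+1}$. A heaviest node is terminal. Its weight exceeds $S_{k+1}/k$, because the weights are not all equal. Deleting it leaves an admissible tree with $k$ leaves, so \eqref{eq:minimal} gives $S_k<(1-1/k)S_{k+1}$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:values}]
If a new node $u$ is heavier than all earlier nodes, it comes last in the recursion. Equation \eqref{eq:balance} then reads $w_u=\delta(u,o)/\kappa$, and $\delta(u,o)$ depends only on the earlier weights. By uniqueness, this formula gives the balanced weight whenever the value it produces exceeds those weights. In this way the sequence $(o,0,1,00)$ receives the weights $1,A_2,A_3,A_4$, and $(o,0,00)$ receives the weights $1,A_2,A'$, where
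\[
 A'=\kappa^{-1}\bigl(\log\tfrac32+A_2(1-\log2)\bigr)=8.068399\ldots.
\]
Up to interchanging children, $(o,0)$ is the only growth sequence of length two, and $(o,0,1)$ and $(o,0,00)$ are the only ones of length three. This settles $k=3$ and $k=4$.

There are five sequences of length four. The sequence $(o,0,1,00)$ has total weight $16.03692\ldots$. By Lemma~\ref{lem:balanced}, the last weight in $(o,0,1,10)$ is at least $A_2A_3>A_4$. By the same lemma, $(o,0,00,01)$ and $(o,0,00,000)$ have total weight at least $1+A_2+A'+A_2^2>18$.

It remains to consider $(o,0,00,1)$. If the last node has weight $x\in(A_2,A')$, the recursion runs in the order $o,0,1,00$. The function $f$ in the proof of Lemma~\ref{lem:balanced} is then
\[
 f(x)=\varphi_x(\kappa A_3)+\varphi_{A'}\bigl(\kappa A'+\varphi_x(\kappa A_3)-\varphi_x(\log2)\bigr)-A'-x.
\]
Direct evaluation gives $f(4.298)=-0.000072\ldots$. Since $f$ is increasing, the balanced weight exceeds $4.298$. The total weight therefore exceeds $16.037$, and $(o,0,1,00)$ is optimal.
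\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:order}]
The upper bound comes from the tensor power argument of \cite{MT84,FGK}. Let $0<c<\beta_k$ and $0<c'<\beta_l$. With probability tending to one, $\A\cap(D^c,D]$ has $k$ subsets with equal sums and $\A\cap[D^{cc'},D^c]$ has $l$ of them. Taking unions shows that $\beta_{kl}\geq\beta_k\beta_l$. Since $\beta_k$ is nonincreasing, $\log(1/\beta_k)/\log k$ converges to its infimum, which must be $1/\eta_*$. Thus $1/\beta_k\geq k^{1/\eta_*}$, and \eqref{eq:transfer} gives the upper bound. Theorem~\ref{thm:main} also gives
\begin{equation}\label{eq:exponent}
 S_k=k^{1/\eta_*+o(1)}\qquad(k\to\infty).
\end{equation}

For the lower bound we must show that $S_k\leq k^{1/\eta_*}$. This is clear for $k=2$. Fix $k\geq3$ and put $W=S_k/(k-1)>1$. We claim that an admissible tree with $w_o=1$ and all weights less than $W^m$ has at most $k^m$ leaves.

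For $m=1$, a larger tree could be pruned to $k-1$ nodes of total weight less than $S_k$, contrary to \eqref{eq:minimal}. For $m>1$, the nodes of weight less than $W$ form an admissible tree with at most $k$ leaves. Each of these leaves is either a leaf of the whole tree or the top of an admissible subtree, with top weight at least $W$. After rescaling, induction shows that there are at most $k^{m-1}$ leaves below each of them. This proves the claim.

Now take a balanced tree with $2k^m$ leaves and total weight $S_{2k^m}$. By the claim, at most $k^m-1$ of its $2k^m-1$ nodes have weight less than $W^m$. Hence $S_{2k^m}\geq(kW)^m$. Letting $m\to\infty$ and using \eqref{eq:exponent}, we obtain $k^{1/\eta_*}\geq kW>S_k$.
\end{proof}

\section{Concluding Remark}

Mao and Song \cite[Theorem~1.2]{MS} show that for $a>\alpha_k$ the integers with $k$ divisors within a factor $1+(\log n)^{-a}$ have density zero. Together with Theorem~\ref{thm:main}, this means that the minimum of $\log(d_k/d_1)$ over divisors $d_1<\cdots<d_k$ of $n$ is $(\log n)^{-(\log3-1)/S_k+o(1)}$ for almost all $n$.

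Corollary~\ref{cor:order} can be rewritten as
\[
 \log S_k\leq\frac{\log k}{\eta_*}\leq\log\Bigl(1+\frac{S_k}{\log3-1}\Bigr).
\]
The exponent $\eta_*$, which enters the lower bounds for the Erd\H{o}s--Hooley function in \cite{FGK,FKT}, is therefore determined to within $O(1/\log k)$ by the single number $S_k$. We have not found a closed form for $\eta_*$, and we do not know whether $k^{1/\eta_*}\alpha_k$ converges. Nor does Theorem~\ref{thm:main} say which growth sequence attains the minimum. Always adding the leaf of least balanced weight is optimal for $k\leq5$, but the margin is already very small at $k=5$.

\section*{Declaration on the use of AI}
The proofs, the numerical evaluations and the text of this paper were produced by an AI model.

\end{document}
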